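\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Rigidity of cocycles beyond fiber bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact amount of bunching needed for H\"older matrix cocycles over hyperbolic systems to be determined by their periodic data. Cocycles with equal periodic data are H\"older cohomologous when their distortion grows at less than twice the rate allowed by fiber bunching, and they need not be continuously cohomologous at twice that rate. With no bunching at all, they are measurably cohomologous for every ergodic measure, and they are $C^\infty$ cohomologous if they are $C^\infty$ and the base is a transitive $C^\infty$ Anosov diffeomorphism.
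\end{abstract}

\maketitle

\section{Introduction}

Two cocycles $A,B:M\to GL(d,\R)$ over a hyperbolic map $f:M\to M$ are \emph{cohomologous} when
\begin{equation}\label{eq:coh}
A(x)=P(f(x))B(x)P(x)^{-1}
\end{equation}
for some $P:M\to GL(d,\R)$, called a \emph{transfer map}. The subject of this paper is whether the values of the cocycles along periodic orbits decide the existence of a regular transfer map.

For H\"older cocycles this is so when $d=1$, by the theorem of Liv\v{s}ic \cite{L}, and when $B=Id$, by the theorem of Kalinin \cite{K}. Pairs of non-commutative cocycles with equal periodic data were treated by Parry \cite{Pa} for compact groups and by Schmidt \cite{Sch} under a bounded distortion condition.

Backes \cite{B} and Sadovskaya \cite{S15} proved that $\alpha$-H\"older cocycles with equal, or $\alpha$-H\"older conjugate, periodic data are cohomologous if they are \emph{fiber bunched}. In the formulation of \cite{B} this means $\theta<\lambda\alpha$, where $\theta$ bounds the growth rate of $\|A^n\|\,\|(A^n)^{-1}\|$ and $\lambda$ is the hyperbolicity rate of $f$. In \cite{S15,S17} the bunching is measured pointwise, and the conjugacy of the periodic data is required to be H\"older at only one periodic point. Recently Kalinin and Sadovskaya \cite{KS} treated cocycles with narrow periodic spectrum, which split into fiber bunched blocks by a theorem of DeWitt and Gogolev \cite{DG}. Conjugacy of the periodic data without any regularity is known to be insufficient \cite{S13}. As far as we know, it was open whether \emph{equality} of the periodic data suffices for general H\"older cocycles, or even for smooth ones.

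Here we settle both questions. For $\alpha$-H\"older cocycles the correct condition is $\theta<2\lambda\alpha$. It implies H\"older cohomology, and for $\alpha\le1$ we obtain the optimal exponent of the transfer map whenever $\theta>\lambda\alpha$. At $\theta=2\lambda\alpha$ there are counterexamples, already for $d=2$. Over Anosov diffeomorphisms the same threshold is valid for all $\alpha>1$, and $C^\infty$ cocycles need no bunching whatsoever. Nor is bunching needed for measurable cohomology.

As in \cite{B,S15}, we define $P$ on the stable and unstable sets of a periodic orbit, compare the two definitions by closing homoclinic orbits, and then extend. Those papers rely on the invariant holonomies of \cite{BGV,V}, which need not exist in our setting. We replace them by two arguments. First, the periodic data single out an invariant family of spaces of matrices on which all return maps are trivial. Second, we control $P$ on finer and finer grids of stable and unstable leaves. The passage between grids is in the spirit of Journ\'e \cite{J}, and it produces the factor $2$. Our counterexamples are triangular, like the measurably but not continuously cohomologous cocycles of Pollicott and Walkden \cite{PW}. The measurable result combines the argument of \cite{B,S15} with Pesin theory, which was applied to the case $B=Id$ in \cite{K,BP}.

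\section{Definitions and Statements}

Let $f$ be a homeomorphism of a compact metric space $(M,d)$. We write $W^s(x)$ for the set of $y$ with $d(f^nx,f^ny)\to0$ as $n\to+\infty$, and $W^s_\varepsilon(x)$ for the set of $y$ with $d(f^nx,f^ny)\le\varepsilon$ for all $n\ge0$. The corresponding sets for $f^{-1}$ are $W^u(x)$ and $W^u_\varepsilon(x)$. We call $f$ \emph{transitive} if some forward orbit is dense; then $f^{-1}$ is transitive too.

\begin{definition}\label{def:hyp}
The homeomorphism $f$ is hyperbolic with rate $\lambda>0$ if, for some $C_1,\varepsilon,\tau>0$,
\begin{itemize}
\item $d(f^ny,f^nz)\le C_1e^{-\lambda n}d(y,z)$ whenever $y,z\in W^s_\varepsilon(x)$ and $n\ge0$;
\item the same holds with $f^{-1}$ and $W^u_\varepsilon(x)$ in place of $f$ and $W^s_\varepsilon(x)$;
\item for $d(x,y)<\tau$ the set $W^s_\varepsilon(x)\cap W^u_\varepsilon(y)$ is a single point $[x,y]$, continuous in $(x,y)$, and $d(x,[x,y])+d(y,[x,y])\le C_1d(x,y)$.
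\end{itemize}
\end{definition}

This is the setting of \cite{B}, where the last inequality is used in the proof of Lemma 4. It includes subshifts of finite type, locally maximal hyperbolic sets and Anosov diffeomorphisms. For an Anosov diffeomorphism, $\lambda$ will be a number such that $\|Df^n|E^s\|$ and $\|Df^{-n}|E^u\|$ are $O(e^{-\lambda n})$.

In general we consider H\"older exponents $0<\alpha\le1$. On manifolds we allow all $\alpha>0$: writing $\alpha=l+\nu$ with $l$ an integer and $0<\nu\le1$, we call a map \emph{$\alpha$-H\"older} if it is $C^l$ and its $l$-th derivative is $\nu$-H\"older.

For $A:M\to GL(d,\R)$ and $n>0$ put $A^0=Id$, $A^n(x)=A(f^{n-1}x)\cdots A(x)$ and $A^{-n}(x)=A^n(f^{-n}x)^{-1}$.

\begin{definition}
The cocycle $A$ is $\theta$-bunched, where $\theta>0$, if there is $C>0$ with
\[
\|A^n(x)\|\,\|A^n(x)^{-1}\|\le Ce^{\theta n}\quad\text{for all }x\in M,\ n\ge0 .
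\]
The cocycles $A$ and $B$ have $\alpha$-H\"older (respectively $C^\infty$) conjugate periodic data if there is a map $Q:M\to GL(d,\R)$ of that regularity such that
\begin{equation}\label{eq:per}
A^n(q)=Q(q)B^n(q)Q(q)^{-1}\quad\text{whenever }f^nq=q .
\end{equation}
They have equal periodic data if one can take $Q=Id$.
\end{definition}

Every continuous cocycle is $\theta$-bunched for some $\theta$, and every transfer map can serve as $Q$ in \eqref{eq:per}.

\begin{theorem}\label{thm:holder}
Let $f$ be a bi-Lipschitz transitive hyperbolic homeomorphism with rate $\lambda$, and let $0<\alpha\le1$. Let $A,B:M\to GL(d,\R)$ be $\alpha$-H\"older cocycles with $\alpha$-H\"older conjugate periodic data. If $A$ is $\theta$-bunched with
\[
\theta<2\lambda\alpha,
\]
then there is a H\"older transfer map $P$. It has exponent $\min\{\alpha,\,2\alpha-\theta/\lambda\}$ if $\theta\ne\lambda\alpha$, and every exponent smaller than $\alpha$ if $\theta=\lambda\alpha$.
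\end{theorem}

The case $\theta<\lambda\alpha$ is the main theorem of \cite{B}.

\begin{theorem}\label{thm:smooth}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a closed manifold.
\begin{itemize}
\item[(a)] Two $C^\infty$ cocycles $A,B:M\to GL(d,\R)$ admit a $C^\infty$ transfer map if and only if they have $C^\infty$ conjugate periodic data.
\item[(b)] Let $\alpha>1$, let $A,B$ be $\alpha$-H\"older with $\alpha$-H\"older conjugate periodic data, and let $A$ be $\theta$-bunched. If $\theta<2\lambda\alpha$, there is a transfer map which is H\"older with some positive exponent. If $\theta<\lambda\alpha$ and $\alpha\notin\Z$, it is $\alpha$-H\"older.
\end{itemize}
\end{theorem}

The next result shows that the bound $2\lambda\alpha$ in both theorems is optimal, as is the exponent $2\alpha-\theta/\lambda$ in Theorem \ref{thm:holder}. It also shows that $C^\infty$ cannot be replaced by any finite smoothness in Theorem \ref{thm:smooth}(a).

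\begin{theorem}\label{thm:example}
Let $f$ be an automorphism of $\mathbb{T}^2$ with eigenvalues of moduli $e^{\pm\lambda}$, $\lambda>0$. Let $d\ge2$, $\alpha>0$ and $0<\theta\le2\lambda\alpha$. There are $\alpha$-H\"older $\theta$-bunched cocycles $A,B:\mathbb{T}^2\to GL(d,\R)$ with equal periodic data such that:
\begin{itemize}
\item[(a)] if $\theta=2\lambda\alpha$, there is no continuous transfer map;
\item[(b)] if $\theta<2\lambda\alpha$, there is no $\beta$-H\"older transfer map with $2\alpha-\theta/\lambda<\beta\le1$.
\end{itemize}
\end{theorem}

Beyond the threshold, the following remains true.

\begin{theorem}\label{thm:meas}
Let $f$, $A$ and $B$ be as in Theorem \ref{thm:holder}, with no bunching assumption. For every ergodic $f$-invariant probability $\mu$ there is a measurable $P:M\to GL(d,\R)$ satisfying \eqref{eq:coh} at $\mu$-almost every point.
\end{theorem}

Below, $C$ and $c$ denote positive constants which may change from line to line, unless they have been fixed explicitly.

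\section{Building the conjugacy on stable and unstable sets}\label{sec:leaves}

In this section $f,A,B,Q$ are as in Theorem \ref{thm:holder} or Theorem \ref{thm:smooth}(b), but no bunching is assumed. We recall the classical shadowing properties; see \cite[Chapter 3]{Bo} and \cite[Section 18.1]{KH}.

\begin{lemma}\label{lem:shadow}
There is $C>0$ such that, for all small $\rho>0$:
\begin{itemize}
\item[(a)] if $d(fx_i,x_{i+1})\le\rho$ for all $i\in\Z$, there is a unique $y$ with $d(f^iy,x_i)\le C\rho$ for all $i$; in particular $f^Ny=y$ if the sequence has period $N$;
\item[(b)] if $d(f^ix,f^iy)\le\rho$ for $|i|\le n$, then $d(x,y)\le C\rho e^{-\lambda n}$.
\end{itemize}
\end{lemma}

In particular, periodic points are dense. By \eqref{eq:per} and the Liv\v{s}ic theorem \cite{L}, there is a continuous $\varphi:M\to\R$ with
\begin{equation}\label{eq:det}
\log|\det A|-\log|\det B|=\varphi\circ f-\varphi .
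\end{equation}

Let $\cE$ be the Euclidean space of $d\times d$ matrices, and define the $\alpha$-H\"older cocycle $F:M\to GL(\cE)$ by $F(x)X=A(x)XB(x)^{-1}$. An $\cE$-valued map $P$ will be called \emph{invariant} if $P(fx)=F(x)P(x)$. Transfer maps are the invariant maps with invertible values, and \eqref{eq:per} says that $F^n(q)Q(q)=Q(q)$ whenever $f^nq=q$.

For a periodic orbit $\cO$, let $W^u(\cO)$ and $W^s(\cO)$ be the unions of the unstable and of the stable sets of its points. The goal of this section is the following.

\begin{proposition}\label{prop:leaves}
There are a periodic point $p$, with orbit $\cO$, and an invariant map $P:W^u(\cO)\cup W^s(\cO)\to\cE$ with $P(p)=Q(p)$, which is $\alpha$-H\"older on each of the sets $f^n(W^u_\varepsilon(p))$ and $f^{-n}(W^s_\varepsilon(p))$, $n\ge0$. When $\alpha>1$, this means that $P$ is locally $\alpha$-H\"older along the immersed manifolds $W^u(\cO)$ and $W^s(\cO)$. The construction of $p$ and $P$ does not depend on $\alpha$.
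\end{proposition}

The starting point is that $Q$ generates a whole space of vectors fixed by the return maps. Put
\[
Q_j(x)=F^j(x)^{-1}Q(f^jx),\qquad V(x)=\operatorname{span}\{Q_j(x):j\in\Z\}.
\]
Let $U$ be the set where $\dim V(x)$ is maximal, and let $\Pi(x)$ be the orthogonal projection onto $V(x)$.

\begin{lemma}\label{lem:V}
We have $F(x)V(x)=V(fx)$ for all $x$, and $F^n(q)$ is the identity on $V(q)$ whenever $f^nq=q$. The set $U$ is open, dense and $f$-invariant, and $\Pi$ is locally $\alpha$-H\"older on $U$.
\end{lemma}

\begin{proof}
The first claim follows from $F(x)Q_j(x)=Q_{j-1}(fx)$. If $f^nq=q$, then
\[
F^n(q)Q_j(q)=F^j(q)^{-1}F^n(f^jq)Q(f^jq)=Q_j(q).
\]
Each $Q_j$ is $\alpha$-H\"older. If finitely many of them form a basis of $V(x)$ at some $x\in U$, they stay independent near $x$, and by maximality they form a basis there too. So $U$ is open and $\Pi$ is locally $\alpha$-H\"older on it. Being nonempty, open and invariant, $U$ is dense.
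\end{proof}

On $U$ consider the non-invertible cocycle $G=F\Pi$. By Lemma \ref{lem:V}, for $n\ge1$,
\begin{equation}\label{eq:G}
G^n(x)=F^n(x)\Pi(x),\qquad G^n(q)=\Pi(q)\quad\text{if }f^nq=q\in U .
\end{equation}
Products of $G$ will be estimated by means of the next lemma.

\begin{lemma}\label{lem:prod}
Let $S_1,\dots,S_n$ and $T_1,\dots,T_n$ be elements of a normed algebra with unit. Suppose that all products of consecutive $S_i$, including the empty one, have norm at most $K$. Then
\[
\|T_1\cdots T_n-S_1\cdots S_n\|\le K\Big(\exp\Big(K\sum_i\|T_i-S_i\|\Big)-1\Big).
\]
\end{lemma}

\begin{proof}
Write $T_i=S_i+(T_i-S_i)$ and expand. A term with $r$ factors of the form $T_i-S_i$ contains $r+1$ blocks of consecutive $S_i$. Hence the left side is at most $K(\prod_i(1+K\|T_i-S_i\|)-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:leaves}]
Fix a periodic point $p\in U$, of least period $k$. Since $U$ is open and invariant, it contains $W^u(\cO)$ and $W^s(\cO)$. For $y$ in these sets we define, respectively,
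\begin{equation}\label{eq:limits}
P^u(y)=\lim_{n\to\infty}F^n(f^{-n}y)Q(f^{-n}y),\qquad
P^s(y)=\lim_{n\to\infty}F^n(y)^{-1}Q(f^ny).
\end{equation}
In the first limit $n$ runs over the residue class modulo $k$ for which $f^{-n}y\to p$, and in the second over the class for which $f^ny\to p$.

We first prove convergence. Let $\cD=W^u_\varepsilon(p)$ or, when $\alpha>1$, let $\cD$ be a small closed disc around $p$ in $W^u(p)$. The $\alpha$-H\"older maps $\cD\to\operatorname{End}(\cE)$ form a Banach algebra, with a norm $\|\cdot\|_\alpha$. As $j\to\infty$, the maps $f^{-jk}|\cD$ converge exponentially to the constant $p$ in the Lipschitz norm, and in the smooth case in every $C^r$ norm. Since $G^k(p)=\Pi(p)$, the maps $T_j=G^k\circ f^{-jk}|\cD$ satisfy
\[
\|T_j-\Pi(p)\|_\alpha\le Ce^{-cj},\qquad\text{and likewise}\quad \|Q\circ f^{-jk}-Q(p)\|_\alpha\le Ce^{-cj}.
\]
Because $\Pi(p)$ is a projection, Lemma \ref{lem:prod} shows that $\|T_1\cdots T_j\|_\alpha$ is bounded. Since $Q(x)\in V(x)$, the term of the first sequence in \eqref{eq:limits} with $n=jk$ equals
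\[
T_1\cdots T_j\,Q(p)+T_1\cdots T_j\,\big(Q\circ f^{-jk}-Q(p)\big)
\]
on $\cD$. The second summand tends to zero in $\|\cdot\|_\alpha$. The first has increments $T_1\cdots T_j(T_{j+1}-\Pi(p))Q(p)$, which are summable in that norm. Thus $P^u$ exists and is $\alpha$-H\"older on $\cD$, and $P^u(p)=Q(p)$.

It follows from \eqref{eq:limits} that $P^u$ exists on all of $W^u(\cO)$, is invariant, and satisfies $P^u(y)\in V(y)$. Invariance carries the regularity to the iterates of $\cD$. The same argument for $f^{-1}$, which has the same spaces $V(x)$, deals with $P^s$.

It remains to see that $P^u(y)=P^s(y)$ for $y\in W^u(\cO)\cap W^s(\cO)$. In the rest of the proof, constants may depend on $y$. The closure of the orbit of $y$ is a compact subset of $U$, so $G$ is H\"older on a neighborhood of it. Products of $G$ along $\cO$ are bounded by \eqref{eq:G}, and the orbit of $y$ approaches $\cO$ exponentially in both directions. Applying Lemma \ref{lem:prod} to the two half-orbits, and then repeating the argument for $f^{-1}$, we get
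\begin{equation}\label{eq:bounded}
\sup_{i\in\Z,\ j\ge1}\|G^j(f^iy)\|<\infty,\qquad
\sup_{j\ge1}\|F^j(y)^{-1}\Pi(f^jy)\|<\infty .
\end{equation}

Let $m,n\to\infty$ in such a way that $f^{-m}y\to p$, $f^ny\to p$ and $|m-n|\le k$. Then $d(f^{-m}y,f^ny)\le Ce^{-\lambda n}$. Lemma \ref{lem:shadow}(a) gives $q=f^{m+n}q$ with $d(f^iq,f^{i-m}y)\le Ce^{-\lambda n}$ for $0\le i<m+n$. For large $n$ we have $q\in U$, and by \eqref{eq:bounded} and Lemma \ref{lem:prod},
\[
\|G^{m+n}(f^{-m}y)-G^{m+n}(q)\|\le Cne^{-cn}.
\]
Now $G^{m+n}(q)=\Pi(q)\to\Pi(p)$ and $P^u(f^{-m}y)\to Q(p)$. Consequently
\[
F^n(y)P^u(y)=G^{m+n}(f^{-m}y)P^u(f^{-m}y)\longrightarrow Q(p).
\]
So the vectors $F^n(y)P^u(y)-Q(f^ny)\in V(f^ny)$ tend to zero. Applying $F^n(y)^{-1}$ and using \eqref{eq:bounded}, we obtain $P^u(y)=P^s(y)$. Hence $P^u$ and $P^s$ together define the required map $P$.
\end{proof}

\section{Extending the conjugacy}

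Let $P$ and $\cO$ be given by Proposition \ref{prop:leaves}. For $n\ge0$ set
\[
\cU_n=f^n\Big(\bigcup_{q\in\cO}W^u_\varepsilon(q)\Big),\qquad
\cS_n=f^{-n}\Big(\bigcup_{q\in\cO}W^s_\varepsilon(q)\Big),\qquad
m_n=1+\sup_{\cU_n\cup\cS_n}\|P\| .
\]
These sets increase to $W^u(\cO)$ and $W^s(\cO)$. By invariance, $m_n$ grows at most exponentially. Fix $n_0$ with $2C_1e^{-\lambda n_0}\le1$. Then $W^u_\varepsilon(x)\subset f^{n_0}(W^u_\varepsilon(f^{-n_0}q))$ for $x\in W^u_\varepsilon(q)$, and so
\begin{equation}\label{eq:n0}
W^u_\varepsilon(x)\subset\cU_{n+n_0}\ \text{ for }x\in\cU_n,\qquad
W^s_\varepsilon(x)\subset\cS_{n+n_0}\ \text{ for }x\in\cS_n .
\end{equation}
The first inclusion and Proposition \ref{prop:leaves} also show that $P$ is $\alpha$-H\"older on $W^u_\varepsilon(x)$ uniformly in $x\in\cU_0$. The same holds for $\cS_0$.

The next lemma says that $\cU_n\cup\cS_n$ is a grid of mesh $O(e^{-\lambda n})$.

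\begin{lemma}\label{lem:mesh}
There are $n_1$ and $C$ such that, for every $x\in M$ and $n\ge n_1$, each of the sets $W^u_\varepsilon(x)\cap\cS_n$ and $W^s_\varepsilon(x)\cap\cU_n$ contains a point at distance at most $Ce^{-\lambda n}$ from $x$.
\end{lemma}

\begin{proof}
By symmetry we consider only $\cS_n$. Every nonempty open set contains a point $y$ with $d(f^jy,p)<\tau$ for arbitrarily large $j$, and the points $f^{-j}[p,f^jy]\in W^s(\cO)$ converge to $y$. So $W^s(\cO)$ is dense, and by compactness some $\cS_r$ meets every open ball of radius $\tau$.

Let $n_1=r+n_0$ and $j=n-n_1$. Choose $z\in\cS_r$ with $d(z,f^jx)<\tau$. By \eqref{eq:n0}, the point $[z,f^jx]$ lies in $\cS_{n_1}\cap W^u_\varepsilon(f^jx)$. Its image under $f^{-j}$ is the point we want.
\end{proof}

Because the mesh is exponentially small, the H\"older constants of $P$ along the grid may be allowed to grow exponentially.

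\begin{proposition}\label{prop:extend}
Let $0<t\le1$ and $0\le\gamma<\lambda t$. Suppose that
\begin{equation}\label{eq:star}
\|P(x)-P(y)\|\le Ce^{\gamma n}m_{n+n_0}\,d(x,y)^t
\end{equation}
for all $n\ge0$, whenever $x\in\cU_n$ and $y\in W^u_\varepsilon(x)$, or $x\in\cS_n$ and $y\in W^s_\varepsilon(x)$. Then $P$ extends to a transfer map on $M$ which is H\"older with exponent $\beta=t-\gamma/\lambda$.
\end{proposition}

\begin{proof}
Let $n\ge n_1$. By Lemma \ref{lem:mesh} and \eqref{eq:star}, for every $x\in\cU_{n+1}$ there is $x'\in\cS_n$ with
\begin{equation}\label{eq:step}
d(x,x')\le Ce^{-\lambda n},\qquad \|P(x)-P(x')\|\le Ce^{-\lambda\beta n}m_{n+1+n_0}.
\end{equation}
The same holds with $\cU$ and $\cS$ interchanged. Therefore
\[
m_{n+1}\le m_n+Ce^{-\lambda\beta n}m_{n+1+n_0}.
\]
Suppose $m_n=O(e^{\kappa n})$. Summing this inequality gives $m_n=O(e^{(\kappa-\lambda\beta)n})$ if $\kappa>\lambda\beta$, and $m_n=O(1)$ if $\kappa<\lambda\beta$. Starting from a large $\kappa$ which is not a multiple of $\lambda\beta$, we conclude after finitely many steps that $m_n$ is bounded.

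Let $X=W^u(\cO)\cup W^s(\cO)$, let $x\in X$ and let $r\ge n_1$. The point $x$ lies in $\cU_n$ for all large $n$, or in $\cS_n$ for all large $n$. Apply \eqref{eq:step} repeatedly to descend from such a level $n$ to level $r$. The parity of $n$ is at our disposal, so we can end in whichever of $\cU_r$ and $\cS_r$ we prefer. Summing geometric series, the endpoint $x'$ satisfies
\[
d(x,x')\le Ce^{-\lambda r},\qquad\|P(x)-P(x')\|\le Ce^{-\lambda\beta r}.
\]

Given distinct nearby points $x,y\in X$, choose $r$ with $e^{-\lambda(r+1)}<d(x,y)\le e^{-\lambda r}$, and take such endpoints $x'\in\cS_r$ and $y'\in\cU_r$. Then $d(x',y')\le Ce^{-\lambda r}<\tau$, and $z=[x',y']$ is within $Ce^{-\lambda r}$ of both. By \eqref{eq:star},
\[
\|P(x')-P(z)\|+\|P(z)-P(y')\|\le Ce^{\gamma r}e^{-\lambda tr}=Ce^{-\lambda\beta r}.
\]
Hence $\|P(x)-P(y)\|\le Cd(x,y)^\beta$. As $P$ is bounded and $X$ is dense, $P$ extends to an invariant $\beta$-H\"older map on $M$.

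Finally, by \eqref{eq:det} the continuous function $|\det P|e^{-\varphi}$ is $f$-invariant, hence constant. It does not vanish at $p$, so $P$ takes values in $GL(d,\R)$.
\end{proof}

\section{Concluding the proofs of Theorems \ref{thm:holder} and \ref{thm:smooth}}

We use the following result of Kalinin \cite[Theorem 1.3]{K}. Suppose that $F$ is a H\"older matrix cocycle over $f$, and that the eigenvalues of $F^n(q)$ have moduli in $[e^{-\theta n},e^{\theta n}]$ whenever $f^nq=q$, $n\ge1$. Then for every $\theta'>\theta$ there is $C$ with
\begin{equation}\label{eq:growth}
\|F^n(x)\|\le Ce^{\theta'|n|}\quad\text{for all }x\in M,\ n\in\Z .
\end{equation}
By \eqref{eq:per}, the eigenvalues of our $F^n(q)$ are quotients of eigenvalues of $A^n(q)$. So \eqref{eq:growth} holds when $A$ is $\theta$-bunched.

In both proofs we check \eqref{eq:star} on $\cU_n$. The estimate on $\cS_n$ follows by replacing $f$ with $f^{-1}$.

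\begin{proof}[Proof of Theorem \ref{thm:holder}]
Choose $\theta'\in(\theta,2\lambda\alpha)$ different from $\lambda\alpha$. Let $x\in\cU_n$ and $y\in W^u_\varepsilon(x)$, and write $x_j=f^{-j}x$, $y_j=f^{-j}y$. Invariance gives
\[
P(x)-P(y)=F^n(y_n)\big(P(x_n)-P(y_n)\big)+\sum_{j=1}^nF^{j-1}(y_{j-1})\big(F(x_j)-F(y_j)\big)P(x_j).
\]
Here $x_j\in\cU_n$ and $d(x_j,y_j)\le C_1e^{-\lambda j}d(x,y)$. Moreover $x_n\in\cU_0$, so that $\|P(x_n)-P(y_n)\|\le Cd(x_n,y_n)^\alpha$. By \eqref{eq:growth},
\[
\|P(x)-P(y)\|\le Cm_n\sum_{j=0}^ne^{(\theta'-\lambda\alpha)j}\,d(x,y)^\alpha .
\]
This is \eqref{eq:star} with $t=\alpha$ and $\gamma=\max\{\theta'-\lambda\alpha,0\}<\lambda\alpha$. By Proposition \ref{prop:extend}, $P$ extends to a transfer map with exponent $\min\{\alpha,2\alpha-\theta'/\lambda\}$. We may take $\theta'$ arbitrarily close to $\theta$, which settles the case $\theta=\lambda\alpha$.

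Since $P$ is now known to be a continuous transfer map, the identity
\[
F^n(x)X=A^n(x)XP(x)^{-1}A^n(x)^{-1}P(f^nx)
\]
shows that \eqref{eq:growth} holds with $\theta'=\theta$. If $\theta\ne\lambda\alpha$, repeating the argument with this value gives the stated exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We begin with (b). Write $\alpha=l+\nu$ as before. For a map $g$ on a closed Euclidean unit ball $\mathbb B$, let $[g]_\alpha$ be the $\nu$-H\"older constant of $D^lg$. We need the interpolation inequalities \cite[Appendix A]{H}
\begin{equation}\label{eq:interp}
\begin{aligned}
\|g\|_{C^l}&\le\eta[g]_\alpha+C_\eta\|g\|_{C^0}\qquad(\eta>0),\\
\|Dg\|_{C^0}&\le C\big(\|g\|_{C^0}+\|g\|_{C^0}^{1-1/\alpha}[g]_\alpha^{1/\alpha}\big).
\end{aligned}
\end{equation}

Let $\cD_x$ be the closed ball of a small fixed radius around $x$ in the leaf $W^u(x)$. Parametrize it by $\phi_x:\mathbb B\to\cD_x$, using rescaled normal coordinates of the leaf. These maps are uniformly bi-Lipschitz and uniformly $C^\infty$. We may take $\varepsilon$ so small that $W^u_\varepsilon(x)\subset\cD_x$, and then $n_0$ so large that $\cD_x\subset\cU_{n+n_0}$ for all $x\in\cU_n$. For $x\in W^u(\cO)$ put $P_x=P\circ\phi_x$. By Proposition \ref{prop:leaves} these maps are $\alpha$-H\"older, uniformly for $x\in\cU_0$.

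Fix $\zeta\ne0$ with $\theta-\lambda\alpha<\zeta<\lambda\alpha$, and then $\theta'$ with $\theta<\theta'<\zeta+\lambda\alpha$. For large $N$ we have $f^{-N}(\cD_x)\subset\cD_{x'}$, where $x'=f^{-N}x$. Invariance gives
\[
P_x=T\cdot(P_{x'}\circ h),\qquad T=F^N\circ f^{-N}\circ\phi_x,\qquad h=\phi_{x'}^{-1}\circ f^{-N}\circ\phi_x .
\]
Here $\|T\|_{C^0}\le Ce^{\theta'N}$ and $\|Dh\|_{C^0}\le Ce^{-\lambda N}$, with $C$ independent of $x$ and $N$. The $\alpha$-H\"older norms of $T$ and $h$ are bounded in terms of $N$ alone.

In the $l$-th derivative of $T\cdot(P_{x'}\circ h)$, the only term containing $D^lP_{x'}$ is $T\cdot(D^lP_{x'}\circ h)(Dh,\dots,Dh)$. Therefore
\[
[P_x]_\alpha\le\|T\|_{C^0}\|Dh\|_{C^0}^\alpha[P_{x'}]_\alpha+C_N\|P_{x'}\|_{C^l}.
\]
Fix $N$ so large that $\|T\|_{C^0}\|Dh\|_{C^0}^\alpha\le\frac12e^{\zeta N}$ for all $x$, and use \eqref{eq:interp} with $C_N\eta=\frac12e^{\zeta N}$. For $x\in\cU_n$ we get
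\[
[P_x]_\alpha\le e^{\zeta N}[P_{x'}]_\alpha+Cm_{n+n_0}.
\]
After $\lceil n/N\rceil$ iterations we reach $\cU_0$. With $\zeta_+=\max\{\zeta,0\}$, it follows that
\begin{equation}\label{eq:high}
[P_x]_\alpha\le Ce^{\zeta_+n}m_{n+n_0}\quad\text{for }x\in\cU_n .
\end{equation}
By \eqref{eq:interp}, $\|DP_x\|_{C^0}\le Ce^{\zeta_+n/\alpha}m_{n+n_0}$. This gives \eqref{eq:star} with $t=1$ and $\gamma=\zeta_+/\alpha<\lambda$. So $P$ extends to a H\"older transfer map.

If $\theta<\lambda\alpha$, we can take $\zeta<0$. Since $P$ is bounded, \eqref{eq:high} then bounds the $\alpha$-H\"older norm of $P_x$ uniformly for $x$ in the dense set $W^u(\cO)$. As $P$ is continuous and the discs $\cD_x$ vary continuously, the Arzel\`a--Ascoli theorem extends this bound to all $x\in M$. The same applies to stable discs. Journ\'e's lemma \cite{J} states that, for $\alpha\notin\Z$, a function which is uniformly $\alpha$-H\"older along two transverse continuous foliations with uniformly smooth leaves is $\alpha$-H\"older. This completes (b).

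In (a) only sufficiency needs proof. The cocycle $A$ is $\theta$-bunched for some $\theta$, and the map $P$ does not depend on $\alpha$. By (b) it is $\alpha$-H\"older for every non-integer $\alpha>\max\{1,\theta/\lambda\}$, so it is $C^\infty$.
\end{proof}

\section{Constructing the counterexamples}

We now prove Theorem \ref{thm:example}. Distances are measured with the maximum norm in coordinates along the eigendirections of $f$.

Take periodic points $p_-,p_+,p'_-,p'_+$ on four different orbits, and points $z\in W^u(p_-)\cap W^s(p_+)$ and $z'\in W^u(p'_-)\cap W^s(p'_+)$. Let $K_-$ and $K_+$ be the closures of $\{f^jz:j<0\}$ and $\{f^jz:j\ge0\}$, and define $K'_\pm$ from $z'$ in the same way. These four compact sets are pairwise disjoint. Fix a small $\delta>0$ such that their mutual distances exceed $2\delta$, and such that each of $z,z'$ is at distance greater than $2\delta$ from the rest of its orbit. Choose smooth functions $\ell:\mathbb{T}^2\to[e^{-\theta},e^\theta]$ and $\psi:\mathbb{T}^2\to[1,2]$ such that:
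\begin{itemize}
\item $\ell=e^{\theta}$ within distance $\delta$ of $K_-\cup K'_-$, and $\ell=e^{-\theta}$ within distance $\delta$ of $K_+\cup K'_+$;
\item $\psi=1$ within distance $\delta$ of $K_-\cup K_+$, and $\psi=2$ within distance $\delta$ of $K'_-\cup K'_+$.
\end{itemize}

Let $\chi:\R^2\to[0,1]$ be smooth, with maximum $1$ and compact support in the open square $(e^{-\lambda}\delta,\delta)^2$. For $n\ge0$ define $g_n(z+w)=\chi(e^{\lambda n}w)$ for $|w|<\delta$, and $g_n=0$ elsewhere. The $g_n$ have pairwise disjoint supports, and
\begin{equation}\label{eq:supp}
f^j(\supp g_n)\subset B(f^jz,\delta)\quad\text{for }|j|\le n .
\end{equation}
Put
\[
a_n=e^{(\theta-2\lambda\alpha)n}\le1,\qquad
u=\sum_{n\ge0}a_n\sum_{|j|\le n}e^{-\theta|j|}\,g_n\circ f^{-j}.
\]

\begin{lemma}\label{lem:u}
The function $u$ is bounded, is continuous at every point outside the orbit of $z$, and equals $\sum_na_ng_n$ on $B(z,\delta)$. The function $b=u\circ f-\ell u$ is $\alpha$-H\"older.
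\end{lemma}

\begin{proof}
We have $u=\sum_{j\in\Z}e^{-\theta|j|}w_{|j|}\circ f^{-j}$, where $w_j=\sum_{n\ge j}a_ng_n$ takes values in $[0,1]$ and is continuous away from $z$. This proves the first two claims. By \eqref{eq:supp} and the choice of $\delta$, only $j=0$ contributes on $B(z,\delta)$.

Again by \eqref{eq:supp}, for $|j|\le n$ we have $\ell\,e^{-\theta|j|}=e^{-\theta|j+1|}$ on the support of $g_n\circ f^{-j}$. So the sums over $j$ in $u\circ f-\ell u$ telescope, and
\[
b=\sum_{n\ge0}e^{-2\lambda\alpha n}g_n\circ f^{n+1}-e^{-\theta}\sum_{n\ge0}e^{-2\lambda\alpha n}g_n\circ f^{-n}.
\]
Write $\alpha=l+\nu$. The $n$-th term of either series has $C^i$ norm at most $C_ie^{2\lambda(i-\alpha)n}$. Taking $i=l$ shows that both series converge in $C^l$. Interpolating between $i=l$ and $i=l+1$ shows that the $l$-th derivatives of the terms have uniformly bounded $\nu$-H\"older constants.

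Within each series the supports are pairwise disjoint. Indeed, if $f^n(\supp g_n)$ met $f^m(\supp g_m)$ for some $m>n$, then by \eqref{eq:supp} the ball $B(z,\delta)$ would meet $B(f^{m-n}z,\delta)$. The other series is treated in the same way. So at most two terms of each series contribute at any pair of points, and $b$ is $\alpha$-H\"older.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Define $u'$ and $b'$ from $z'$ in the same manner, and put $u_1=u+u'$ and $u_2=u+2u'=\psi u_1$. Let $\mathbf e$ be the row vector $(1,0,\dots,0)\in\R^{d-1}$. In blocks of sizes $1$ and $d-1$, let
\[
S(t)=\begin{pmatrix}1&t\mathbf e\\0&Id\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}\ell&0\\0&Id\end{pmatrix},\qquad
Q=\begin{pmatrix}1&0\\0&\psi\,Id\end{pmatrix}.
\]
For $i=1,2$ define
\[
A_i=S(u_i\circ f)\,\Lambda\,S(u_i)^{-1}=\begin{pmatrix}\ell&(b+ib')\mathbf e\\0&Id\end{pmatrix}.
\]
These cocycles are $\alpha$-H\"older by Lemma \ref{lem:u}. They are $\theta$-bunched because $\Lambda$ is and the $u_i$ are bounded.

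If $f^nq=q$, then $A_i^n(q)=S(u_i(q))\Lambda^n(q)S(u_i(q))^{-1}$. Since $Q$ commutes with $\Lambda^n$ and $QS(u_2)Q^{-1}=S(u_1)$, we get $A_1^n(q)=Q(q)A_2^n(q)Q(q)^{-1}$. So the $\alpha$-H\"older $\theta$-bunched cocycles $A=A_1$ and $B=(Q\circ f)A_2Q^{-1}$ have equal periodic data. As $Q$ is smooth, it suffices to prove (a) and (b) for the pair $A_1,A_2$.

Let $P$ be continuous with $A_1=(P\circ f)A_2P^{-1}$, and let $Z$ be the union of the orbits of $z$ and $z'$. The map $R=S(u_1)^{-1}PS(u_2)$ is bounded, is continuous at the points outside $Z$, and satisfies $R\circ f=\Lambda R\Lambda^{-1}$. In blocks, $R_{11}$ and $R_{22}$ are $f$-invariant, and
\[
R_{12}\circ f=\ell R_{12},\qquad R_{21}\circ f=\ell^{-1}R_{21}.
\]
Boundedness forces $R_{12}=0$ on $W^s(p_-)$ and $R_{21}=0$ on $W^s(p_+)$. These leaves are dense, so both blocks vanish outside $Z$.

Since $P_{21}=R_{21}$ is continuous, it vanishes everywhere. Then $P_{11}=R_{11}$ and $P_{22}=R_{22}$ are continuous and $f$-invariant, hence constant, and $P_{11}\ne0$. Outside $Z$, the equation $R_{12}=0$ becomes
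\[
P_{12}=u\,(\mathbf eP_{22}-P_{11}\mathbf e)+u'\,(\mathbf eP_{22}-2P_{11}\mathbf e).
\]
At least one of the two constant vectors in parentheses is nonzero. Suppose it is the first; the other case is identical. On $B(z,\delta)\setminus\{z\}$, which misses $Z$, the block $P_{12}$ is then a fixed nonzero vector times $\sum_na_ng_n$. So its oscillation on $B(z,\delta e^{-\lambda n})$ is at least $ca_n$ for every $n$.

If $\theta=2\lambda\alpha$, then $a_n=1$ and this contradicts continuity. Otherwise $a_n=(e^{-\lambda n})^{2\alpha-\theta/\lambda}$, which gives (b).
\end{proof}

\section{Constructing a measurable conjugacy}

This section proves Theorem \ref{thm:meas}. The measure $\mu$ may give no weight to the set $U$. We therefore replace $V$ by the directions with zero Lyapunov exponent, over a space of pseudo-orbits. We keep $F$, $\cE$ and $\varphi$ from Section \ref{sec:leaves}.

Fix $c>0$ such that $4c$ is smaller than $\lambda\alpha$ and than the modulus of every nonzero Lyapunov exponent of $(F,\mu)$. Let $\eta=c/10$. The Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KH} provides an invariant set $M_0$ of full measure, a measurable map $L:M_0\to GL(\cE)$ and an orthogonal splitting $\cE=\cE^-\oplus\cE^0\oplus\cE^+$ with the following properties. First, $|n|^{-1}\log\|L(f^nx)^{\pm1}\|\to0$ as $|n|\to\infty$. Second, $\Delta(x)=L(fx)^{-1}F(x)L(x)$ is bounded, preserves the splitting, and satisfies
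\[
\|\Delta|\cE^-\|\le e^{-3c},\qquad\|\Delta^{-1}|\cE^+\|\le e^{-3c},\qquad\|\Delta^{\pm1}|\cE^0\|\le e^\eta .
\]
Let $\pr$ be the projection onto $\cE^0$.

There is a set of positive measure on which $\|L(f^ix)^{\pm1}\|\le Ce^{\eta|i|}$ for all $i\in\Z$. Given a small $\rho>0$, choose in it a subset $Y$ of positive measure and diameter at most $\rho$, such that $\|L(x)^{-1}L(y)-Id\|\le\rho$ for $x,y\in Y$. Discarding a null set, we may assume that every point of $Y$ returns to $Y$ infinitely often in both directions. Until $\rho$ is fixed, constants do not depend on it.

Let $\Omega$ be the set of sequences $\omega=(x_i)_{i\in\Z}$ in $M_0$ such that
\begin{itemize}
\item $x_i\in Y$ for infinitely many positive and infinitely many negative $i$;
\item for each $i$, either $x_{i+1}=fx_i$, or both $x_{i+1}$ and $fx_i$ lie in $Y$.
\end{itemize}
Let $\sigma$ be the shift on $\Omega$, and let $\pi(\omega)$ be the shadowing point given by Lemma \ref{lem:shadow}(a), so that $\pi\circ\sigma=f\circ\pi$. We write $\omega\sim_n\omega'$ if the two sequences agree for $|i|\le n$. These relations define the topology of $\Omega$. Put
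\[
\hat F(\omega)=L(x_1)^{-1}F(\pi\omega)L(x_0).
\]

\begin{lemma}\label{lem:center}
If $\rho$ is small, there are linear maps $\Gamma(\omega):\cE^0\to\cE$ and $R(\omega)\in GL(\cE^0)$ such that:
\begin{itemize}
\item[(a)] $\hat F(\omega)\Gamma(\omega)=\Gamma(\sigma\omega)R(\omega)$ and $\|R(\omega)^{\pm1}\|\le e^{2\eta}$;
\item[(b)] $\|\Gamma(\omega)-\Gamma(\omega')\|+\|R(\omega)-R(\omega')\|\le Ce^{-cn}$ if $\omega\sim_n\omega'$;
\item[(c)] $\pr\Gamma(\omega)=Id$, and $\xi=\Gamma(\omega)\pr\xi$ whenever $(\hat F^i(\omega)\xi)_{i\in\Z}$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=\min\{|i|:f^ix_0\in Y\}$. By the definition of $\Omega$, we have $x_i=f^ix_0$ for $|i|<r$. Lemma \ref{lem:shadow}(b) gives $d(\pi\omega,x_0)\le C\rho e^{-\lambda r}$, and $d(\pi\omega,\pi\omega')\le Ce^{-\lambda\max\{n,r\}}$ if $\omega\sim_n\omega'$. The norms of $L(x_0)$ and $L(x_1)^{-1}$ are at most $Ce^{\eta r}$, and $\|L(x_1)^{-1}L(fx_0)-Id\|\le\rho$. Hence
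\begin{equation}\label{eq:hatF}
\|\hat F(\omega)-\Delta(x_0)\|\le C\rho^\alpha,\qquad
\|\hat F(\omega)-\hat F(\omega')\|\le Ce^{-cn}\ \text{ if }\omega\sim_n\omega' .
\end{equation}

For $\kappa\in\{c,2c\}$ and a sequence $\xi=(\xi_i)$ in $\cE$, let $\|\xi\|_\kappa=\sup_ie^{-\kappa|i|}\|\xi_i\|$. Given $v\in\cE^0$ and a sequence $h$ of finite norm, the problem
\[
\xi_{i+1}=\Delta(x_i)\xi_i+h_i,\qquad\pr\xi_0=v
\]
has a unique solution of finite norm, and $\|\xi\|_\kappa\le C(\|v\|+\|h\|_\kappa)$. To see this, sum the $\cE^-$ component from $-\infty$, the $\cE^+$ component from $+\infty$ and the $\cE^0$ component from $0$, using $\eta<\kappa<3c$. By \eqref{eq:hatF} and a Neumann series, the same holds with $\hat F(\sigma^i\omega)$ in place of $\Delta(x_i)$, once $\rho$ is small.

For this second problem, with $h=0$, define $\Gamma(\omega)v=\xi_0$. Then $\|\Gamma(\omega)v-v\|\le C\rho^\alpha\|v\|$. Put $R(\omega)=\pr\hat F(\omega)\Gamma(\omega)$, which is within $C\rho^\alpha$ of $\Delta(x_0)|\cE^0$. For small $\rho$, this estimate and the uniqueness of solutions give (a) and (c).

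If $\omega\sim_n\omega'$, the difference of the corresponding solutions $\xi,\xi'$ solves the problem for $\omega$ with initial value $0$ and $h_i=(\hat F(\sigma^i\omega)-\hat F(\sigma^i\omega'))\xi'_i$. By \eqref{eq:hatF},
\[
\|h_i\|\le C\min\{1,e^{-c(n-|i|)}\}\,e^{c|i|}\|v\|,
\]
so $\|h\|_{2c}\le Ce^{-cn}\|v\|$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
Fix $\rho$ as in Lemma \ref{lem:center}, and let $v(\omega)=\pr L(x_0)^{-1}Q(\pi\omega)$. If $\sigma^N\omega=\omega$, then $\hat F^N(\omega)$ fixes $L(x_0)^{-1}Q(\pi\omega)$. So Lemma \ref{lem:center} yields
\begin{equation}\label{eq:vper}
L(x_0)\Gamma(\omega)v(\omega)=Q(\pi\omega),\qquad R^N(\omega)v(\omega)=v(\omega).
\end{equation}

Choose $\bar x\in Y$, with first return time $k$. Let $\bar\omega$ be the periodic sequence which repeats $\bar x,\dots,f^{k-1}\bar x$. Let $\Omega_0\subset\Omega$ consist of the sequences which agree with a shift of $\bar\omega$ near $-\infty$, and with a shift of $\bar\omega$ near $+\infty$. Cutting sequences at visits to $Y$ shows that $\Omega_0$ is dense. For $\omega\in\Omega_0$ define
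\[
s^u(\omega)=\lim_{m\to\infty}R^m(\sigma^{-m}\omega)v(\bar\omega),\qquad
s^s(\omega)=\lim_{n\to\infty}R^n(\omega)^{-1}v(\bar\omega),
\]
along the residue classes modulo $k$ for which $\sigma^{-m}\omega\to\bar\omega$ and $\sigma^n\omega\to\bar\omega$. By \eqref{eq:vper} and Lemma \ref{lem:center}, the increments of these sequences are $O(e^{(2\eta-c)m})$ and $O(e^{(2\eta-c)n})$. So both limits exist, and they are invariant under $R$.

We claim that $s^u=s^s$. Take large $m,n$ in these classes with $|m-n|\le k$, and let $\omega'\in\Omega$ be the sequence of period $m+n$ which agrees with $\omega$ for $-m\le i<n$. Then $\omega'\sim_{2n-O(1)}\omega$ and $\sigma^{-m}\omega'\sim_{n-O(1)}\bar\omega$, where the $O(1)$ terms depend on $\omega$. The vector $v'=v(\sigma^{-m}\omega')$ is thus within $O(e^{-cn})$ of $v(\bar\omega)$. By \eqref{eq:vper},
\[
R^m(\sigma^{-m}\omega')v'=R^n(\omega')^{-1}v' .
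\]
Replacing $\omega'$ by $\omega$ and $v'$ by $v(\bar\omega)$ changes each side by $O(ne^{(2\eta-c)n})$. This proves the claim. Denote the common value by $s(\omega)$.

Suppose that $\omega,\omega'\in\Omega_0$ agree for all $i\le n$, where $n\ge0$. The sequence $R^j(\sigma^{-j}\omega')R^j(\sigma^{-j}\omega)^{-1}$, $j\ge0$, has increments at most $Ce^{4\eta j-c(n+j)}$. So it converges to a holonomy $H$ with $\|H-Id\|\le Ce^{-cn}$, and the definition of $s^u$ gives $s(\omega')=Hs(\omega)$. Using $s^s$, the same holds for sequences which agree for all $i\ge-n$. If only $\omega\sim_n\omega'$, we pass through the sequence with the past of $\omega$ and the future of $\omega'$, and obtain
\[
\|s(\omega')-s(\omega)\|\le Ce^{-cn}\|s(\omega)\|,
\]
with $C$ independent of $\omega$, $\omega'$ and $n$. Hence $s$ extends continuously to $\Omega$, and $s(\sigma\omega)=R(\omega)s(\omega)$.

Put $\hat P(\omega)=L(x_0)\Gamma(\omega)s(\omega)$. Then $\hat P(\sigma\omega)=F(\pi\omega)\hat P(\omega)$, and $\hat P(\bar\omega)=Q(\pi\bar\omega)$ by \eqref{eq:vper}. By \eqref{eq:det}, the continuous function $|\det\hat P|e^{-\varphi\circ\pi}$ is $\sigma$-invariant. Every orbit in $\Omega_0$ accumulates at $\bar\omega$, so this function is a nonzero constant on $\Omega_0$, and hence on $\Omega$.

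By ergodicity, for $\mu$-almost every $x$ the orbit $\omega(x)=(f^ix)_{i\in\Z}$ belongs to $\Omega$, and $\pi(\omega(x))=x$. The map $P(x)=\hat P(\omega(x))$ has invertible values and satisfies \eqref{eq:coh}. It is measurable, because it is obtained from measurable maps by countably many limits, the sequences being cut at successive visits to $Y$.
\end{proof}

\begin{remark}
If $A$, $B$ and $Q$ take values in a closed subgroup of $GL(d,\R)$, then so does the map $P$ of Theorems \ref{thm:holder} and \ref{thm:smooth}, by \eqref{eq:limits}. In those theorems it is also enough that all the periodic data be conjugate, with a conjugacy $Q$ that is regular on one nonempty open set. Indeed, one multiplies $Q$ by a cut-off function supported in that set, and chooses $p\in U$ where the cut-off equals $1$.
\end{remark}

\begin{remark}
In contrast with the fiber bunched case \cite{S15,S17}, regularity of $Q$ at a single fixed point does not suffice when $\theta=\lambda\alpha$. Consider the shift on $\{0,1,2\}^\Z$ with $d(x,y)=e^{-\lambda\min\{|i|:x_i\ne y_i\}}$. Let $\ell(x)=1$ if $x_0=0$, and $\ell(x)=e^{-\theta}$ otherwise. Let $b(x)=1-e^{-\theta}$ if $x_0=2$, and $b(x)=0$ otherwise. The function
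\[
u(x)=\sum_{j\ge1}\ell(f^{-1}x)\cdots\ell(f^{-j+1}x)\,b(f^{-j}x)\in[0,1]
\]
solves $u\circ f=\ell u+b$, and it is $\alpha$-H\"older at the fixed point $1^\infty$. So $Q=S(u)$ conjugates the periodic data of the locally constant $\theta$-bunched cocycles $\left(\begin{smallmatrix}\ell&b\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$.

A continuous transfer map would have $P_{21}=0$, a constant $P_{22}\ne0$, and $P_{12}=P_{22}u$ at all periodic points other than $0^\infty$. This is impossible, since $u=0$ on the orbit of $(0^n1)^\infty$ and $u=1$ on the orbit of $(0^n2)^\infty$, and both families accumulate at $0^\infty$.
\end{remark}

\begin{remark}
We do not determine the best regularity of $P$ in two cases: when $\alpha\le1$ and $\theta=\lambda\alpha$, and when $\alpha>1$ and $\lambda\alpha\le\theta<2\lambda\alpha$.
\end{remark}

\end{document}
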